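\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gld}{gld}
\DeclareMathOperator{\wgld}{wgld}
\DeclareMathOperator{\clK}{cl.Kdim}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\fm}{\mathfrak m}

\title[Chains of primes and global dimension]{The classical Krull dimension of a Noetherian ring can exceed its global dimension}
\author{Claude}
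\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a commutative Noetherian ring, the length of a chain of prime ideals is at most the global dimension. This bound is known to persist for Noetherian PI rings, and it is a long-standing question whether it holds for all left and right Noetherian rings. We show that it does not. For every $r\ge 2$ we construct a finitely generated prime Noetherian algebra which has global dimension at most $3r$ and contains a chain of prime ideals of length $4r-1$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, Noetherian means left and right Noetherian. The \emph{classical Krull dimension} $\clK R$ of a ring $R$ is the supremum of the lengths of chains of prime ideals of $R$. By the theorem of Auslander, Buchsbaum and Serre, a commutative Noetherian ring of finite global dimension satisfies $\clK R=\gld R$. In the noncommutative case equality fails already for the Weyl algebras, and what one can hope for is the inequality
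\begin{equation}\label{e-main}
  \clK R\le \gld R .
\end{equation}

A chain condition on one side is not enough for this: Jategaonkar \cite{Jat} constructed principal right ideal domains with arbitrarily long chains of prime ideals. For Noetherian rings there are several positive results. Resco, Small and Stafford \cite{RSS} proved \eqref{e-main} for semiprime PI rings, and Goodearl and Small \cite{GS} proved it for all PI rings. Brown and Warfield \cite{BW} established it for fully bounded rings whose cliques are classically localizable, and hence for fully bounded algebras over an uncountable field.

The general question is usually asked for the Krull dimension of Gabriel and Rentschler; see the test problems in \cite[Appendix]{GW}. That dimension is at least $\clK R$, so \eqref{e-main} is the weakest form of the expected bound. It cannot be refuted by exhibiting long chains of one-sided ideals, and it is vacuous for simple rings. We show that even this form is false, for finitely generated algebras, and by an arbitrarily large margin.

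\begin{thm}\label{t-main}
Let $k$ be a field of characteristic $2$ which is not algebraic over $\mathbb F_2$. Let $r\ge2$ and $d\ge 3r$ be integers. Then there exists a finitely generated prime Noetherian $k$-algebra $R$ with
\[
  \gld R\le d\qquad\text{and}\qquad \clK R\ge d+r-1 .
\]
\end{thm}

For instance, there is a prime Noetherian algebra of global dimension at most $6$ with a chain of prime ideals of length $7$.

The idea is to find a ring $S$ with many prime ideals which has a finite projective overring $U$ of small global dimension. We then build a ring which inherits the primes of $S$, but whose global dimension is governed by that of $U$. There are three steps.

\begin{enumerate}
\item Let $T$ be a quantum torus in two variables and $\sigma$ a hyperbolic automorphism of $T$. Then $\sigma$ has no finite orbits on the simple $T$-modules, and so $C=T[z^{\pm1};\sigma]$ is hereditary. A tensor product of $r$ such algebras with independent parameters has global dimension at most $r$.
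\item In characteristic $2$, the ring $M_6(T)$ is finite and projective over a subalgebra $B$ which has finite global dimension and admits a homomorphism onto $k$. The automorphism $\sigma$ acts on $B$ and fixes this homomorphism. Hence $B[z^{\pm1};\sigma]$ has a chain of primes of length $2$, although its overring $M_6(C)$ is hereditary. Tensor products give $S\subset U$ with $\clK S\ge 2r$, $\gld S\le 3r$ and $\gld U\le r$.
\item A subidealizer $R$ in $M_2(U[t_1,\dots,t_j])$ satisfies $\clK R\ge \clK S+j$, while $\gld R\le \gld U+j+1$ for large $j$.
\end{enumerate}

Several of the ingredients are classical. The algebra $B$ arises by applying Auslander's endomorphism ring construction \cite{Aus} to the simple ring of Zalesski\u{\i} and Neroslavski\u{\i} \cite{ZN}. The global dimension of skew polynomial rings and of quantum tori was studied by Rosenberg and Stafford \cite{RS} and by McConnell and Pettit \cite{MP}. The proof of Lemma~\ref{l-periodic} is a case of the method of Bieri and Strebel \cite{BS}, which Brookes and Groves \cite{BG} adapted to crossed products. Idealizer constructions of the kind used in the last step go back to Robson \cite{Rob}. An automorphism which has no finite orbits on simple modules, but fixes the invariant that one wants to keep, was used by Smertnig \cite{Sme} to prescribe class groups of simple Dedekind domains.

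Section~\ref{s-back} collects general facts. The three steps are Theorem~\ref{t-tensor}, Proposition~\ref{p-pair} and Proposition~\ref{p-glue} in Section~\ref{s-main}.

\section{Background: dimensions, skew Laurent rings and quantum tori}\label{s-back}

All rings are algebras over a field $k$, and $\otimes$ means $\otimes_k$. Modules are right modules unless stated otherwise. The quotient division ring of a Noetherian domain $P$ is $\Frac P$. Our reference for Noetherian rings is \cite{MR}.

\subsection{Dimensions}

We write $\pd$ and $\fd$ for projective and flat dimension, and $\wgld$ for weak global dimension. For a Noetherian ring the left, right and weak global dimensions coincide. If $0\to M'\to M\to M''\to0$ is exact, then
\[
  \pd M'\le\max\{\pd M,\ \pd M''-1\},\qquad \pd M''\le\max\{\pd M,\ \pd M'+1\},
\]
and likewise for $\fd$. The union of a continuous well-ordered chain of modules, starting at $0$ and with factors of flat dimension at most $n$, has flat dimension at most $n$. Over a hereditary Noetherian domain, finitely generated torsion modules have finite length \cite[\S5.4]{MR}.

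\begin{lemma}\label{l-regular}
If a proper ideal $I$ of a Noetherian ring $A$ contains a regular element, then $\clK A\ge\clK A/I+1$.
\end{lemma}

\begin{proof}
A regular element is regular modulo the prime radical \cite[\S4.1]{MR}, and therefore lies in no minimal prime. So every chain of primes containing $I$ can be extended downwards.
\end{proof}

\begin{lemma}\label{l-tensor}
Let $A$ be a hereditary Noetherian domain and $F$ an algebra. Suppose that $\wgld(E\otimes F)\le n$ whenever $E=\Frac A$ or $E=\End_A(V)$ for a simple $A$-module $V$. Then $\wgld(A\otimes F)\le n+1$.
\end{lemma}

\begin{proof}
Let $M$ be an $A\otimes F$-module. Its $A$-torsion elements form a submodule, so we may assume that $M$ is torsion or torsion-free over $A$.

A nonzero torsion module $M$ contains a simple $A$-module $V$. Let $E=\End_A(V)$. The $V$-isotypic component of the $A$-socle of $M$ is an $A\otimes F$-submodule. It is isomorphic to $Y\otimes_EV$, where $Y=\Hom_A(V,M)$ is an $E\otimes F$-module. Apply $-\otimes_EV$ to a flat resolution of $Y$ of length at most $n$. The resulting terms are direct limits of direct sums of copies of $V\otimes F$, and so have flat dimension at most $1$. Thus $\fd(Y\otimes_EV)\le n+1$. Every torsion module has a continuous filtration with factors of this form, and hence has flat dimension at most $n+1$.

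A torsion-free module $M$ embeds in $M\otimes_A\Frac A$ with torsion cokernel. The latter is a module over the flat localization $(\Frac A)\otimes F$, so its flat dimension is at most $n$. Hence $\fd M\le n$.
\end{proof}

\subsection{Skew Laurent polynomial rings}

For an automorphism $\tau$ of $P$, the ring $P[z^{\pm1};\tau]$ is defined by $za=\tau(a)z$. It is Noetherian, or a domain, if $P$ is. Moreover
\[
\gld P[z^{\pm1};\tau]\le\gld P+1\quad\text{and}\quad \gld P[t]=\gld P+1
\]
by \cite[Theorem 7.5.3]{MR}. A simple $P$-module is \emph{$\tau$-periodic} if it is isomorphic to its twist by $\tau^n$ for some $n\ne0$. The first assertion of the next lemma is well known (compare \cite{RS}). We include the proof because it also gives the second.

\begin{lemma}\label{l-skew}
Let $P$ be a hereditary Noetherian domain which is not a division ring. Let $\tau$ be an automorphism such that no simple $P$-module is $\tau$-periodic, and let $A=P[z^{\pm1};\tau]$.
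\begin{enumerate}
\item $A$ is a hereditary Noetherian domain.
\item If $V$ is a simple $A$-module, then $\End_A(V)$ embeds in a matrix algebra over $\Frac P$, or in $\End_P(V_0)$ for a simple $P$-module $V_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=\Frac P$. The localization of $A$ at $P\setminus\{0\}$ is the principal ideal domain $K[z^{\pm1};\tau]$.

(1) A nonzero $P$-torsion $A$-module contains a simple $P$-module $V_0$. The simple $P$-modules $V_0z^n$ are pairwise non-isomorphic, so
\[
V_0A=\bigoplus_{n\in\bZ}V_0z^n\cong V_0\otimes_PA .
\]
This module has flat dimension at most $1$. By filtration, so does every $P$-torsion $A$-module. A $P$-torsion-free $A$-module $M$ embeds in $M\otimes_PK$, which has flat dimension at most $1$, and the cokernel is $P$-torsion. Hence $\wgld A\le1$.

(2) If $V$ is $P$-torsion-free, then $V\otimes_PK$ is a nonzero proper quotient of $K[z^{\pm1};\tau]$. It is therefore finite-dimensional over $K$, and $\End_A(V)$ acts on it. Otherwise $V=\bigoplus_nV_0z^n$ as above, and every endomorphism of $V$ preserves $V_0$.
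\end{proof}

\subsection{Quantum tori}

Let $q\in k^\times$. The \emph{quantum torus} $T=T_q$ has basis $\{X^\gamma\mid\gamma\in\bZ^2\}$ and multiplication
\[
  X^\gamma X^\delta=q^{\det(\gamma,\delta)}X^{\gamma+\delta}.
\]
The elements $x=X^{(1,0)}$ and $y=X^{(0,1)}$ satisfy $xy=q^2yx$, and $T$ is a skew Laurent extension of $k[x^{\pm1}]$. The group $\mathrm{SL}_2(\bZ)$ acts on $T$ by permuting the basis. We fix
\[
  \sigma=\begin{pmatrix}5&2\\2&1\end{pmatrix},\qquad C_q=T_q[z^{\pm1};\sigma].
\]
The matrix $\sigma$ is congruent to the identity modulo $2$. Its eigenvalues are $3\pm2\sqrt2$, so no nonzero power of $\sigma$ preserves a rational line in $\bR^2$ or in its dual.

\section{Construction and main results}\label{s-main}

We begin with the global dimension of tensor products of the algebras $C_q$. The induction will require coefficients in a division algebra.

\begin{lemma}\label{l-periodic}
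Let $E$ be a division algebra and $P=E\otimes T_q$. Every $\sigma$-periodic simple $P$-module $V$ is finite-dimensional over $E$.
\end{lemma}

\begin{proof}
For $f=\sum a_\gamma X^\gamma\in P$ let $\supp f=\{\gamma\mid a_\gamma\ne0\}$. Fix $0\ne v\in V$. Call a nonzero linear form $\chi$ on $\bR^2$ \emph{good} if $v=vf$ for some $f\in P$ such that $\chi$ is negative on $\supp f$.

This notion does not depend on $v$. Indeed, let $0\ne w\in V$, and write $w=va$ and $v=wb$. Then $w=wbf^la$ for all $l\ge0$, and $\chi$ is negative on $\supp(bf^la)$ for large $l$. For some $n\neq 0$ there is a $\sigma^n$-semilinear bijection of $V$. It follows that the set of good forms is invariant under $\sigma^{\pm n}$.

Choose $0\ne h\in P$ with $vh=0$. If $\chi$ attains its maximum on $\supp h$ at a single point $\gamma$, write $h=aX^\gamma+h'$ with $\gamma\notin\supp h'$. Then $v=-vh'X^{-\gamma}a^{-1}$, so $\chi$ is good. Thus the forms that are not good lie on finitely many rational lines. They form a $\sigma^n$-invariant set, and no rational line has a finite orbit. Hence every nonzero form is good.

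By compactness of the unit circle, there are $\epsilon>0$ and $f_1,\dots,f_m\in P$ with $v=vf_i$ for all $i$ and the following property: for each unit vector $u$ there is an $i$ such that $\langle u,\delta\rangle\le-\epsilon$ for all $\delta\in\supp f_i$. Given $\gamma\ne0$, choose $i$ for $u=\gamma/|\gamma|$. Then
\[
  vX^\gamma\in\sum_{\delta\in\supp f_i}vX^{\gamma+\delta}E,
  \qquad |\gamma+\delta|^2\le|\gamma|^2-2\epsilon|\gamma|+|\delta|^2 .
\]
The right-hand side of the inequality is smaller than $|\gamma|^2$ for all but finitely many $\gamma$. By induction on $|\gamma|^2$, finitely many of the $vX^\gamma$ span $V$ over $E$.
\end{proof}

\begin{defi}
Let $\Theta$ be a torsion-free subgroup of $k^\times$. A division algebra $E$ \emph{avoids} $\Theta$ if $\Theta\cap[E^\times,E^\times]=\{1\}$.
\end{defi}

The Dieudonn\'e determinant \cite{Die} is a homomorphism $\GL_m(E)\to E^\times/[E^\times,E^\times]$ which maps a scalar matrix $c$ to the class of $c^m$. Hence, if $E$ avoids $\Theta$, then no $c\in\Theta\setminus\{1\}$ is a product of commutators in $\GL_m(E)$. In particular, every division subalgebra of $M_m(E)$ avoids $\Theta$.

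\begin{prop}\label{p-hereditary}
Let $\Theta=\langle q\rangle\times\Theta'$ be a torsion-free subgroup of $k^\times$ with $q\ne1$, and let $E$ be a division algebra avoiding $\Theta$. Then $A=E\otimes C_q$ is a hereditary Noetherian domain. The division algebras $\Frac A$ and $\End_A(V)$, for $V$ a simple $A$-module, avoid $\Theta'$.
\end{prop}

\begin{proof}
The ring $P=E\otimes T_q$ is the skew Laurent extension of the principal ideal domain $E[x^{\pm1}]$ by the automorphism $x\mapsto q^{-2}x$. Simple $E[x^{\pm1}]$-modules are finite-dimensional over $E$. If one of them were periodic, the operator $x$ would be conjugate to $q^{2n}x$ in some $\GL_m(E)$, with $n\ne0$. This would make $q^{2n}$ a commutator, which is impossible. So $P$ is hereditary by Lemma~\ref{l-skew}.

Since $q^2$ is the commutator of $x$ and $y$, no nonzero $P$-module is finite-dimensional over $E$. By Lemma~\ref{l-periodic}, no simple $P$-module is $\sigma$-periodic. Thus $A=P[z^{\pm1};\sigma]$ is hereditary by Lemma~\ref{l-skew}.

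Applying Lemma~\ref{l-skew}(2) twice, we see that $\End_A(V)$ embeds in a matrix algebra over $\Frac P$, over $\Frac E[x^{\pm1}]$, or over $E$. These three are subalgebras of $\Frac A$. It therefore remains to show that $\Frac A$ avoids $\Theta'$.

Let $\lambda\ne0$ be a linear form on $\bR^2$ with $\lambda\circ\sigma=(3+2\sqrt2)\lambda$. It is injective on $\bZ^2$. Order the monomials $X^\gamma z^m$ first by $m$ and then by $\lambda(\gamma)$. This order is compatible with multiplication on both sides. Taking leading terms thus gives a multiplicative map
\[
  A\setminus\{0\}\to E^\times G,\qquad G=\{\,q^iX^\gamma z^m\mid i,m\in\bZ,\ \gamma\in\bZ^2\,\}.
\]
By the Ore condition it extends to a group homomorphism on $(\Frac A)^\times$, which is the identity on $k^\times$. The groups $E^\times$ and $G$ commute elementwise. So if $c\in\Theta'$ is a product of commutators in $(\Frac A)^\times$, then $c\in[E^\times,E^\times]\,G$. As $c$ is a scalar, $cq^i\in[E^\times,E^\times]$ for some $i$. Hence $cq^i=1$, and so $c=1$.
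\end{proof}

\begin{thm}\label{t-tensor}
If $q_1,\dots,q_r\in k^\times$ are multiplicatively independent, then $C_{q_1}\otimes\dots\otimes C_{q_r}$ is a Noetherian domain of global dimension at most $r$.
\end{thm}

\begin{proof}
The algebra is an iterated skew Laurent extension of $k$, and so is a Noetherian domain. We show by induction on $r$ that
\[
  \wgld(E\otimes C_{q_1}\otimes\dots\otimes C_{q_r})\le r
\]
for every division algebra $E$ avoiding $\langle q_1,\dots,q_r\rangle$. The case $r=0$ is trivial. For $r\ge1$, let $A=E\otimes C_{q_1}$ and $F=C_{q_2}\otimes\dots\otimes C_{q_r}$. By Proposition~\ref{p-hereditary} and the induction hypothesis, Lemma~\ref{l-tensor} applies with $n=r-1$. This proves the claim, and we take $E=k$.
\end{proof}

We turn to the second step. From now on, $k$ has characteristic $2$. Fix $q\in k^\times$, write $T=T_q$, and let
\[
  \Lambda=T\oplus Tg,\qquad g^2=1,\qquad gX^\gamma=X^{-\gamma}g .
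\]
The elements $g_\gamma=X^\gamma g$ satisfy
\begin{equation}\label{e-conj}
  g_\gamma^2=1,\qquad X^\delta g_\gamma X^{-\delta}=g_{\gamma+2\delta}.
\end{equation}
In what follows $a$ ranges over $\{0,1\}^2$. The left $\Lambda$-module $Q_a=\Lambda/\Lambda(1+g_a)$ is free of rank one over $T$, with basis the image $v_a$ of $1$. Writing endomorphisms of left modules on the right, we define
\[
  Q=\Lambda\oplus\bigoplus_aQ_a,\qquad B=\End_\Lambda(Q)\subset B'=\End_T(Q)\cong M_6(T).
\]
If $N$ is one of the five summands of $Q$, then $\Hom_\Lambda(Q,N)$ is a finitely generated projective left $B$-module, and $\Hom_\Lambda(N,Q)$ is a finitely generated projective right $B$-module.

\begin{lemma}\label{l-proj}
$B'$ is a finitely generated projective $B$-module on both sides.
\end{lemma}

\begin{proof}
We have $Q\cong T^6$ over $T$. Also $\Hom_T(\Lambda,T)\cong\Lambda$ as left $\Lambda$-modules, a basis being the projection with kernel $Tg$. By adjunction,
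\begin{align*}
  B'&\cong\Hom_\Lambda(\Lambda\otimes_TQ,Q)\cong\Hom_\Lambda(\Lambda,Q)^6&&\text{as right $B$-modules,}\\
  B'&\cong\Hom_\Lambda(Q,\Hom_T(\Lambda,Q))\cong\Hom_\Lambda(Q,\Lambda)^6&&\text{as left $B$-modules.}\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{l-noeth}
$B$ is a finitely generated algebra, and $A\otimes B$ is Noetherian for every Noetherian algebra $A$.
\end{lemma}

\begin{proof}
We identify $\End_T(Q_a)$ with $T$. Then $\End_\Lambda(Q_a)$ is the centralizer of $g_a$ in $T$. It contains the subalgebra $T_a$ generated by
\[
  \xi_a=x+g_axg_a\in x+k^\times x^{-1}\quad\text{and}\quad\eta_a=y+g_ayg_a\in y+k^\times y^{-1}.
\]
We claim that $A\otimes T$ is a Noetherian $A\otimes T_a$-module on both sides. By symmetry we treat the right side.

Filter $A\otimes T$ by giving $A$ degree $0$ and $X^\gamma$ degree $|\gamma_1|+|\gamma_2|$. It suffices to prove the ascending chain condition for $A$-submodules of the associated graded ring that are stable under the symbols of $\xi_a$ and $\eta_a$. In the graded ring, $X^\gamma\xi_a$ is a nonzero scalar multiple of $X^{\gamma+(1,0)}$ if $\gamma_1>0$, and of $X^{\gamma-(1,0)}$ if $\gamma_1<0$. It is a combination of both if $\gamma_1=0$. The same holds for $\eta_a$ and the second coordinate.

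Hence, for $i=0,1,2$, the $X^\gamma$ with at least $i$ nonzero coordinates span a stable $A$-submodule. The successive factors split into nine pieces, according to the signs of $\gamma_1$ and $\gamma_2$. The piece at the origin is $A$. The piece on an open half-axis is a cyclic module over a polynomial ring over $A$, whose variable acts as $\xi_a$ or $\eta_a$. The piece on an open quadrant is a cyclic module over the tensor product of $A$ with a quantum plane, whose variables act as $\xi_a$ and $\eta_a$. All nine pieces are Noetherian, and the claim follows.

Let $\Delta=\Lambda\times\prod_aT_a$, a block diagonal subalgebra of $B$. As in Lemma~\ref{l-proj}, the $\Delta$-module $B'$ is isomorphic to $\Lambda^6\oplus\bigoplus_aT^6$ on either side, where the $a$-th summand is acted on through $T_a$. The ring $A\otimes\Lambda$ is Noetherian. So $A\otimes B'$, and with it $A\otimes B$, is a Noetherian $A\otimes\Delta$-module on both sides. Thus $A\otimes B$ is a Noetherian ring. For $A=k$ we see that $B$ is a finitely generated module over the finitely generated algebra $\Delta$.
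\end{proof}

\begin{lemma}\label{l-smooth}
The $B$-bimodule $B$ has projective dimension at most $2$. Consequently $\gld(A\otimes B)\le\gld A+2$ for every Noetherian algebra $A$.
\end{lemma}

\begin{proof}
Let $W\cong\bZ^2\rtimes\{\pm1\}$ be the group of units $cX^\gamma g^i$ of $\Lambda$, with $c\in k^\times$, taken modulo scalars. It acts on $\bR^2$, with $X^\gamma$ acting by translation and $g$ by $-1$. Tile the plane by squares with vertex set $\frac12\bZ^2$. Then $W$ permutes the edges and the squares freely, with finitely many orbits. The vertices form four orbits, represented by the points $a/2$, whose stabilizers are the groups $H_a=\langle g_a\rangle$. Let
\[
  0\to K_2\to K_1\to K_0\to k\to0
\]
be the augmented cellular chain complex with coefficients in $k$. It is exact. It is also contractible as a complex of $kH_a$-modules: the vertex $a/2$ splits the augmentation, and what remains is a bounded exact complex of free $kH_a$-modules.

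Tensor this complex with $Q$, and let the units $X^\gamma g^i$ act diagonally. We obtain a complex of $\Lambda$-$B$-bimodules. The functor $\Hom_\Lambda(Q,-)$ is the direct sum of the underlying space and the four spaces of $H_a$-invariants. Therefore
\[
  0\to L_2\to L_1\to L_0\to B\to0,\qquad L_i=\Hom_\Lambda(Q,K_i\otimes Q),
\]
is an exact sequence of $B$-bimodules. For $i=1,2$, the module $K_i\otimes Q$ is a direct sum of copies of the induced module $\Lambda\otimes Q$. So $L_i$ is a direct sum of copies of $\Hom_\Lambda(Q,\Lambda)\otimes\Hom_\Lambda(\Lambda,Q)$, which is a projective bimodule. Similarly $K_0\otimes Q\cong\bigoplus_a\Lambda\otimes_{kH_a}Q$. It thus suffices to show that $\Hom_\Lambda(Q,\Lambda\otimes_{kH_a}Q)$ has projective dimension at most $2$ as a bimodule.

Write $H=H_a$ and $\nu=1+g_a$, and let $\alpha\colon kH\to k$ be the augmentation. For a left $kH$-module $V$ consider the complex
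\begin{equation}\label{e-aus}
  0\to V^H\to(kH\otimes V^H)\oplus V\to(kH\otimes V)\oplus V^H\to V\to0,
\end{equation}
where $H$ acts only on the factors $kH$ and on the last term. The maps are
\[
  w\mapsto(\nu\otimes w,\,w),\qquad
  (h\otimes w,\,v)\mapsto(h\otimes w+\nu\otimes v,\ \alpha(h)w+\nu v),\qquad
  (h\otimes v,\,w)\mapsto hv+w .
\]
For $V=k$ and for $V=kH$, the first map is split injective, with cokernel $kH$ and $kH\oplus k$ respectively. The second map carries this cokernel isomorphically onto the kernel of the third map, which is split surjective. Every $kH$-module is a direct sum of copies of $k$ and $kH$. Hence \eqref{e-aus} is always split exact over $kH$.

The complex \eqref{e-aus} is natural in $V$, so for $V=Q$ it is $B$-linear. Applying the functor $\Hom_\Lambda(Q,\Lambda\otimes_{kH}-)$ gives a bimodule resolution of length $2$. Its terms are direct sums of bimodules $\Hom_\Lambda(Q,N)\otimes\Hom_\Lambda(N',Q)$ with $N,N'\in\{\Lambda,Q_a\}$, and these are projective. This proves the first assertion.

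Finally, let $M$ be an $A\otimes B$-module. Tensoring $M$ over $B$ with a projective bimodule resolution of $B$ of length $2$ gives a resolution of $M$. Its terms are direct summands of direct sums of copies of $M\otimes B$, and these have projective dimension at most $\pd_AM$.
\end{proof}

Extend $\sigma$ to $\Lambda$ by $\sigma(g)=g$. Since $\sigma$ is the identity modulo $2$, we have $\sigma a=a+2\delta_a$ with $\delta_a\in\bZ^2$. By \eqref{e-conj}, $\sigma(g_a)=X^{\delta_a}g_aX^{-\delta_a}$. Hence there is a $\sigma$-semilinear bijection $s$ of the $\Lambda$-module $Q$ which equals $\sigma$ on $\Lambda$ and maps $v_a$ to $X^{\delta_a}v_a$. Conjugation by $s$ is an automorphism $\tau$ of $B'$ which preserves $B$. We define
\[
  S_q=B[z^{\pm1};\tau]\subset U_q=B'[z^{\pm1};\tau].
\]

\begin{prop}\label{p-pair}
\begin{enumerate}
\item $S_q$ is a finitely generated algebra, and $U_q\cong M_6(C_q)$ is a finitely generated projective $S_q$-module on both sides.
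\item For every nonzero Noetherian algebra $A$, the algebra $A\otimes S_q$ is Noetherian, and
\[
  \gld(A\otimes S_q)\le\gld A+3,\qquad \clK(A\otimes S_q)\ge\clK A+2 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) On $B'\cong M_6(T)$, the automorphism $\tau$ differs from the entrywise action of $\sigma$ by an inner automorphism. So $U_q\cong M_6(C_q)$. We have $U_q\cong B'\otimes_BS_q$ as right $S_q$-modules and $U_q\cong S_q\otimes_BB'$ as left $S_q$-modules. The remaining claims now follow from Lemmas~\ref{l-proj} and~\ref{l-noeth}.

(2) The ring $A\otimes S_q$ is a skew Laurent extension of $A\otimes B$. So it is Noetherian, and satisfies the bound on the global dimension, by Lemmas~\ref{l-noeth} and~\ref{l-smooth}.

To find prime ideals, consider the action of $1+g$ on $Q$. It has square zero; let $\widehat Q=\ker(1+g)/\im(1+g)$. The summand $\Lambda$ is free over $k\langle g\rangle$. On $Q_a$ we have $gv_a=X^{-a}v_a$, so $g$ interchanges the lines spanned by $X^\gamma v_a$ and $X^{-\gamma-a}v_a$. These lines are distinct unless $a=\gamma=0$. Thus $Q$ is the direct sum of $kv_0$ and a free $k\langle g\rangle$-module, and $\widehat Q$ is one-dimensional, spanned by the class of $v_0$.

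The action of $B$ on $\widehat Q$ gives a homomorphism $\varepsilon\colon B\to k$. The map $s$ commutes with $g$, so it also acts on $\widehat Q$, and therefore $\varepsilon\circ\tau=\varepsilon$. Hence $\varepsilon$ extends to a surjection
\[
  \pi\colon A\otimes S_q\to A[z^{\pm1}].
\]
Let $c\in B$ be the identity on $\Lambda$ and map each $v_a$ to $\xi_av_a$. Since $\xi_0v_0=(1+g)xv_0$, we have $\varepsilon(c)=0$. In $M_6(T)$ the element $c$ is a diagonal matrix with nonzero diagonal entries. So $c$ is regular in $U_q$, and $1\otimes c$ is a regular element of $A\otimes S_q$ lying in $\ker\pi$. Applying Lemma~\ref{l-regular} to $\ker\pi$, and then to the ideal $(z-1)$ of $A[z^{\pm1}]$, we obtain
\[
  \clK(A\otimes S_q)\ge\clK A[z^{\pm1}]+1\ge\clK A+2 .\qedhere
\]
\end{proof}

The last step works over any field. Its main feature is that, for large $j$, the global dimension of $S$ does not enter the bound.

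\begin{prop}\label{p-glue}
Let $S\subset U$ be Noetherian algebras such that $U$ is prime and is a finitely generated projective $S$-module on both sides. Let $u<n$ be integers with $\gld U\le u$ and $\gld S\le n$. For $j\ge1$ put $A=U[t_1,\dots,t_j]$, $I=t_1A+\dots+t_jA$, and
\[
  R=R_j=\begin{pmatrix}S+I&I\\A&A\end{pmatrix}\subset M_2(A).
\]
Then $R$ is a prime Noetherian algebra, which is finitely generated if $S$ is. Moreover
\[
  \clK R\ge\clK S+j,\qquad \gld R\le\max\{n,\ u+j+1\}.
\]
\end{prop}

\begin{proof}
The ring $R$ contains $S[t_1,\dots,t_j]$ as scalar matrices, and $M_2(A)$ is a finitely generated module over this subring on both sides. So $R$ is Noetherian, and it is finitely generated if $S$ is. It is prime because it contains the nonzero ideal $M_2(I)$ of the prime ring $M_2(A)$.

For $j\ge2$, setting $t_j=0$ gives a surjection $R_j\to R_{j-1}$ with nonzero kernel. Furthermore,
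\[
  J=\begin{pmatrix}I&I\\A&A\end{pmatrix}
\]
is a nonzero ideal of $R$ with $R/J\cong S$. As all the rings $R_i$ are prime, $\clK R_j\ge\clK S+j$.

We now bound the projective dimension of right $R$-modules. As a right $R$-module, $M_2(A)$ is the direct sum of two copies of $e_{22}R=(A,A)$, so it is projective. Therefore
\begin{equation}\label{e-over}
  \pd_RN\le\pd_{M_2(A)}N\le u+j\quad\text{for every $M_2(A)$-module $N$.}
\end{equation}

Next let $N$ be an $S$-module, regarded as an $R$-module. We claim that
\begin{equation}\label{e-quot}
  \pd_RN\le\max\{\pd_SN,\ u+j\}.
\end{equation}
Let $\fm$ be the ideal $(t_1,\dots,t_j)$ of $k[t_1,\dots,t_j]$, so that $I=U\otimes\fm$. The sequence of $S$-$R$-bimodules $0\to(I,I)\to e_{11}R\to S\to0$ splits over $S$, and its terms are projective left $S$-modules. We obtain an exact sequence
\[
  0\to N\otimes_S(I,I)\to N\otimes_Se_{11}R\to N\to0,
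\]
whose middle term has projective dimension at most $\pd_SN$ over $R$. The left term is the $M_2(A)$-module which corresponds under Morita equivalence to the $A$-module $(N\otimes_SU)\otimes\fm$. Since $\fm$ has projective dimension $j-1$ over $k[t_1,\dots,t_j]$, this $A$-module has projective dimension at most $u+j-1$. Now \eqref{e-quot} follows from the first inequality in \eqref{e-over}.

Finally, let $L$ be any $R$-module, and consider the exact sequence
\[
  0\to K\to L\otimes_RJ\to L\to L/LJ\to0 .
\]
Since $J$ is a right ideal of $M_2(A)$, the term $L\otimes_RJ$ is an $M_2(A)$-module, and so $\pd_R(L\otimes_RJ)\le u+j$. The modules $K$ and $L/LJ$ are annihilated by $J$, so they are $S$-modules. By \eqref{e-quot}, $\pd_R(L/LJ)\le\max\{n,u+j\}$.

For $K$ we can do better. It is contained in $Y=\{v\in L\otimes_RJ\mid vJ=0\}$. We have $e_{22}\in J$ and $(Ue_{11})J\subset J$. So the action of $Ue_{11}$ makes $Y$ a $U$-module, extending its $S$-module structure. As $U$ is projective over $S$, we get $\pd_SY\le u\le n-1$. Since also $\pd_S(Y/K)\le n$, it follows that $\pd_SK\le n-1$. By \eqref{e-quot}, $\pd_RK\le\max\{n-1,u+j\}$. Hence $LJ\cong(L\otimes_RJ)/K$ has projective dimension at most $\max\{n,u+j+1\}$, and so does $L$.
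\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
The field $k$ contains a rational function field over $\mathbb F_2$. Distinct irreducible polynomials provide multiplicatively independent elements $q_1,\dots,q_r\in k^\times$. Let
\[
  S=S_{q_1}\otimes\dots\otimes S_{q_r}\ \subset\ U=U_{q_1}\otimes\dots\otimes U_{q_r}.
\]
By Proposition~\ref{p-pair}, applied $r$ times, $S$ is a finitely generated Noetherian algebra with $\gld S\le3r$ and $\clK S\ge2r$. Moreover, $U$ is a finitely generated projective $S$-module on both sides, and it is a matrix ring over $C_{q_1}\otimes\dots\otimes C_{q_r}$. By Theorem~\ref{t-tensor}, $U$ is prime Noetherian with $\gld U\le r$.

Apply Proposition~\ref{p-glue} with $u=r$, $n=3r$ and $j=d-r-1$. The resulting algebra $R$ is finitely generated, prime and Noetherian, and
\[
  \gld R\le\max\{3r,d\}=d,\qquad \clK R\ge2r+j=d+r-1 .\qedhere
\]
\end{proof}

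\begin{remark}
\begin{enumerate}
\item The injective dimension of $R$ on either side is at most $d$. So the height of a prime ideal in a Noetherian ring is not bounded by the injective dimension either. The Gabriel--Rentschler Krull dimension of $R$ is at least $d+r-1$ on both sides.
\item Characteristic $2$ is used only in the construction of the pair $B\subset B'$. In any other characteristic, $1+g$ is a scalar multiple of an idempotent and the homomorphism $\varepsilon$ does not arise. By Proposition~\ref{p-glue}, a counterexample to \eqref{e-main} over another field would follow from any pair $S\subset U$ as in that proposition with $\clK S\ge\gld U+2$. We do not know whether such a pair exists in characteristic $0$.
\item The rings constructed here have finite classical Krull dimension. We do not know whether this is true of every Noetherian ring of finite global dimension.
\end{enumerate}
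\end{remark}

\end{document}
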